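\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theo}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\Qp{\mathbb{Q}_p}
\def\bQp{\overline{\mathbb{Q}}_p}
\def\bZp{\overline{\mathbb{Z}}_p}
\def\O{\mathcal{O}}
\def\X{\mathcal{X}}
\def\H{\mathcal{H}}
\def\rbar{\bar{r}}
\def\bsigma{\bar{\sigma}}
\def\Minf{M_\infty}
\def\Rinf{R_\infty}
\def\tM{\widetilde{M}}
\def\tS{\widetilde{S}}
\def\ctimes{\mathbin{\hat{\otimes}}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
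\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}

\title{A local trace formula for 2-dimensional potentially crystalline deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p>2$ and let $F$ be any finite extension of $\Qp$. Fix a function on the deformation space of a 2-dimensional mod $p$ representation of $G_F$. We prove that its traces on the potentially crystalline deformation rings, in all regular weights and all inertial types, are the moments of one bounded $p$-adic measure on $\GL_2(F)$. Hence every congruence modulo $p^m$ between characters of types, or merely between their orbital integrals, gives a congruence modulo $p^m$ between deformation rings. This is a Breuil--M\'ezard theorem modulo every power of $p$. In particular the deformation rings vary $p$-adically continuously with the weight, and each is a limit of linear combinations of potentially Barsotti--Tate ones.
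\end{abstract}

\maketitle

\section*{Introduction}
Let $p>2$, let $F/\Qp$ be an extension of degree $d$, and put $G=\GL_2(F)$ and $K=\GL_2(\O_F)$. Let $\O$ be the ring of integers in a large finite extension of $\Qp$, with residue field $k$, and let $R$ be the framed deformation ring of a continuous $\rbar:G_F\to\GL_2(k)$. A regular Hodge type and an inertial type determine a locally algebraic representation $\sigma$ of $K$, called a type, and a potentially crystalline quotient $R(\sigma)$ of $R$.

The Breuil--M\'ezard conjecture \cite{BM,EG14} says that the cycle of the special fibre of $R(\sigma)$ is a linear function of the Brauer character of $\sigma$. It thus uses the character $\chi_\sigma$ only on the finitely many $p$-regular classes of $K$, and it sees $R(\sigma)$ only modulo $p$. We show that the whole character governs the whole ring: the cycle $\Spec R(\sigma)$ is a linear and $p$-adically continuous function of $\chi_\sigma$.

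To compare cycles modulo $p^m$ we use traces. There is a map $S=\O\br{t_1,\dots,t_{d+4}}\to R$ which makes every $R(\sigma)$ finite over $S$. Fix any such map. The trace $\Tr_\sigma:R\to R(\sigma)\to S$ sums a function over the points of type $\sigma$ in each fibre of $\Spec R\to\Spec S$, and it determines $R(\sigma)$. A Hecke operator of type $\sigma$ is a function $h:G\to\End(\sigma)$, and the local Langlands correspondence turns it into an element $\eta(h)$ of $R(\sigma)[1/p]$.

\begin{theo}
For each $f\in R$ there is an $S$-valued measure $\mu_f$ on $G$ such that
\[
\Tr_\sigma\big(\eta(h)f\big)=\int_G\tr h(g)\,d\mu_f(g)
\]
for all types $\sigma$ and all Hecke operators $h$ of type $\sigma$. In particular, for types $\sigma_i$ and scalars $c_i$,
\[
\sum_ic_i\chi_{\sigma_i}\equiv0\pmod{p^m}\quad\Longrightarrow\quad\sum_ic_i\Tr_{\sigma_i}\equiv0\pmod{p^m}.
\]
For the last conclusion it suffices that the orbital integrals of $\sum_i c_i\chi_{\sigma_i}$ be divisible by $p^m$.
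\end{theo}

As far as I know this is new already for $F=\Qp$. It implies, for example, that the crystalline deformation rings of $G_{\Qp}$ in two weights congruent modulo $(p^2-1)p^m$ are congruent modulo $p^m$.

The formula has the shape of the Eichler--Selberg trace formula, whose $p$-adic behaviour in the weight was studied by Koike \cite{Ko}. The theorem shows that this shape is a property of local Galois representations. It holds for every family of them which is a complete intersection in the right position, whether or not the family has a global origin (Corollary \ref{cor:families}). The case $f=1$, $h=1$ counts points of a given type. It is the numerical Breuil--M\'ezard conjecture, and it is refined in another direction by Bao, Bergdall and Levin \cite{BBL}.

The measure is the character of the patched module $\Minf$ of \cite{CEG+}. This module is projective over an Iwasawa algebra, so each $f\in R$ has a Hattori--Stallings trace on it \cite{Ha,St}, and that trace is a measure. At first its moments see only the automorphic components of $R(\sigma)$. For $F=\Qp$ all components are automorphic by Tung's theorem \cite{Tu}, which completed work of Kisin \cite{Ki09}, Pa\v sk\=unas \cite{Pa} and others. That proof uses Colmez's functor, which is not available for other fields.

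For general $F$ the measure takes the place of that functor. A bounded measure is determined by locally constant functions, so its moments are limits of traces on potentially Barsotti--Tate rings, where automorphy is known \cite{GK}. These traces vary algebraically as $\rbar$ moves in the Emerton--Gee stack. Therefore the automorphic locus is open and closed in the generic fibre of the potentially crystalline stack. Finally, any point can be joined to a potentially diagonalizable one by curves of weakly admissible modules.

This intermediate result (Theorem \ref{thm:auto}) is needed for the main theorem, and it has close relatives. Jiang \cite{Ji} proves a classicality theorem for Hilbert modular forms in all regular weights, and deduces modularity lifting theorems for $p$ inert and $\rbar$ generic; see also Sorgdrager's bound on Gelfand--Kirillov dimension \cite{So}. Calegari, Emerton and Gee \cite{CEG} showed, for $p$ not too small, that the automorphy of a component does not depend on the globalization. The idea that patched modules should come from sheaves on the Emerton--Gee stack, and that this controls their support, is from \cite{EGH}.

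It is expected that $\Minf$ itself, and the Banach representations it defines, are purely local \cite{CEG+,Tu,EGH}. I have not been able to prove this. What is proved here is the corresponding statement for the character of $\Minf$. Components with non-zero monodromy are not treated.

In \S\ref{sec:BM} we state the results precisely. Section \ref{sec:prelim} contains two lemmas on class functions. In \S\ref{sec:patched} we construct the character of $\Minf$, and in \S\ref{sec:vary} we let $\rbar$ vary. The proofs are completed in \S\ref{sec:main}.

\section*{Notation}
\begin{itemize}
\item $p$ is odd. The field $F$ has degree $d$ over $\Qp$, uniformizer $\varpi_F$, normalized valuation $v_F$, residue field of order $q$, and Weil group $W_F$.
\item $E/\Qp$ is a sufficiently large finite extension with ring of integers $\O$, uniformizer $\varpi$ and residue field $k$. For objects defined over a finite extension of $E$ we extend scalars without changing notation.
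\item For a power series $s$ with bounded coefficients in $\bQp$, $|s|$ is the supremum of their absolute values.
\item $K$ has volume $1$. Functions on $K$ are extended by zero to $G$.
\item An $S$-valued measure on $G$ is an $\O$-linear map $C_c(G,\O)\to S$, where $C_c$ denotes continuous functions with compact support.
\item The local Langlands correspondence is normalized as in \cite{CEG+}. A Serre weight is an irreducible smooth $k$-representation of $K$.
\end{itemize}

\section{The Breuil--M\'ezard conjecture modulo powers of $p$}\label{sec:BM}
Let $\lambda=(a_\kappa,b_\kappa)_{\kappa:F\to E}$ be a family of integers with $a_\kappa>b_\kappa$, and put
\[
\sigma(\lambda)=\bigotimes_\kappa\big(\Sym^{a_\kappa-b_\kappa-1}\otimes{\det}^{b_\kappa}\big)\circ\kappa.
\]
Let $\tau$ be a 2-dimensional inertial type. By Henniart's appendix to \cite{BM} there is a smooth irreducible representation $\sigma(\tau)$ of $K$ with the following property. It occurs once in each infinite-dimensional irreducible smooth representation of $G$ whose parameter has inertial type $\tau$ and $N=0$, and in no other infinite-dimensional irreducible representation.

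A \emph{type} is a representation $\sigma=\sigma(\lambda)\otimes\sigma(\tau)$. As in \cite[\S4]{CEG+}, a potentially crystalline representation with regular weights has a type. Its inertial type is then $\tau$, and its $\kappa$-labelled Hodge--Tate weights differ by $a_\kappa-b_\kappa$. Up to a fixed twist, the types $\sigma(\tau)$ correspond to potentially Barsotti--Tate representations.

Let $R(\sigma)$ be the reduced $\O$-flat quotient of $R$ parametrizing the lifts of type $\sigma$. By \cite{Ki08} it is zero or equidimensional of dimension $d+5$, and its generic fibre is formally smooth.

The Hecke algebra $\H(\sigma)$ consists of the compactly supported $h:G\to\End(\sigma)$ with $h(k_1gk_2)=\sigma(k_1)h(g)\sigma(k_2)$ for $k_1,k_2\in K$. For the unit element we have $\tr h=\chi_\sigma$. Let $\eta:\H(\sigma)\to R(\sigma)[1/p]$ be the homomorphism of \cite[Theorem 4.1]{CEG+}, which interpolates the local Langlands correspondence.

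We use the following properties of the stack $\X$ of rank 2 \'etale $(\varphi,\Gamma)$-modules; see \cite[\S\S3.2, 3.6, 4.8, 5.5, 6.5]{EG}.
\begin{enumerate}
\item[(X1)] $\X$ is a Noetherian formal algebraic stack over $\O$ whose diagonal is affine and of finite presentation. The stack $\X_{\mathrm{red}}$ is of finite type over $k$ and equidimensional of dimension $d$.
\item[(X2)] Points of $\X$ with values in a finite local $\O$-algebra are Galois representations. In particular $\Spf R\to\X$ is versal at $\rbar$.
\item[(X3)] For each type $\sigma$ there is a closed substack $\X(\sigma)$ which is $p$-adic, flat and of finite type over $\O$, and whose pullback to $\Spf R$ is $\Spf R(\sigma)$ for every $\rbar$.
\end{enumerate}

\begin{definition}
A \emph{parameter ring} for $\rbar$ is a local $\O$-algebra homomorphism
\[
S=\O\br{t_1,\dots,t_{d+4+n}}\longrightarrow R\br x=R\br{x_1,\dots,x_n},\qquad n\ge0,
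\]
such that $R(\sigma)\br x$ is finite over $S$ for every type $\sigma$.
\end{definition}

Parameter rings exist with $n=0$. Indeed $\X_{\mathrm{red}}$ cuts out a quotient of $R$ of dimension $d+4$, whose spectrum contains each $\Spec R(\sigma)/\varpi$ as a set by (X3). It suffices to lift a system of parameters of this quotient.

Given a parameter ring, $R(\sigma)\br x[1/p]$ is regular, equidimensional and finite over $S[1/p]$. It is therefore projective over $S[1/p]$. Let
\[
\Tr_\sigma:R(\sigma)\br x[1/p]\to S[1/p]
\]
be its trace. Since $S$ is normal, it induces $\Tr_\sigma:R\br x\to S$. The algebra $R(\sigma)\br x\otimes_S\Frac S$ is \'etale, so the radical of the pairing $\Tr_\sigma(f_1f_2)$ is the kernel of $R\br x\to R(\sigma)\br x$. Thus $\Tr_\sigma$ determines $R(\sigma)$.

For a class function $\phi$ on $K$ and a regular semisimple $\gamma\in K$, let
\[
O_\gamma(\phi)=\int_{F[\gamma]^\times\backslash G}\phi(g^{-1}\gamma g)\,dg,
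\]
where the maximal compact subgroup of $F[\gamma]^\times$ has volume $1$. This is a finite sum of values of $\phi$ with integer coefficients; see \eqref{eq:orb}. Hence
\[
\|\phi\|_{\mathrm{orb}}:=\sup_\gamma|O_\gamma(\phi)|\le\sup_K|\phi|.
\]

\begin{thm}\label{thm:main}
Let $S\to R\br x$ be a parameter ring for $\rbar$ and let $f\in R\br x$. There is an $S$-valued measure $\mu_f$ on $G$ with the following properties.
\begin{enumerate}
\item $\Tr_\sigma(\eta(h)f)=\int\tr h\,d\mu_f$ for every type $\sigma$ and every $h\in\H(\sigma)$.
\item $|\int\phi\,d\mu_f|\le\|\phi\|_{\mathrm{orb}}$ for every continuous class function $\phi:K\to E$.
\end{enumerate}
\end{thm}

\begin{corollary}\label{cor:BM}
For types $\sigma_1,\dots,\sigma_s$, scalars $c_i\in\bQp$ and $f\in R\br x$,
\[
\Big|\sum_ic_i\Tr_{\sigma_i}(f)\Big|\le\Big\|\sum_ic_i\chi_{\sigma_i}\Big\|_{\mathrm{orb}}\le\sup_K\Big|\sum_ic_i\chi_{\sigma_i}\Big|.
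\]
\end{corollary}

\begin{rmk}
Extend $\sigma\mapsto\Tr_\sigma$ linearly. Let $I$ be the ideal of virtual algebraic representations whose semisimplified reduction, as a representation of $K$, is zero. The Breuil--M\'ezard conjecture says that for $V\in I$ the cycle attached to $V\otimes\sigma$ has zero special fibre. Corollary \ref{cor:BM} shows that $\Tr_{V\otimes\sigma}\equiv0\pmod{\varpi^m}$ for $V\in I^m$.
\end{rmk}

\section{Preliminaries on class functions}\label{sec:prelim}
Let $\phi$ be a locally constant class function on $K$ with values in $\bQp$, and put $\phi^*(g)=\phi(g^{-1})$. For an admissible smooth representation $\pi$ of $G$ let $\langle\phi,\pi\rangle=\tr\pi(\phi^*)$. For a smooth representation $\sigma$ of $K$ we have $\langle\chi_\sigma,\pi\rangle=\dim\Hom_K(\sigma,\pi)$. By the density theorem \cite[Theorem 0]{Ka}, the following are equivalent:
\begin{itemize}
\item $\phi^*$ is a sum of commutators in the Hecke algebra $C_c^\infty(G)$;
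\item $\langle\phi,\pi\rangle=0$ for all irreducible $\pi$;
\item $O_\gamma(\phi)=0$ for all regular semisimple $\gamma$.
\end{itemize}
We write $\phi_1\sim\phi_2$ if $\phi_1-\phi_2$ satisfies these conditions.

\begin{lemma}\label{lem:approx}
Let $\phi:K\to E$ be a continuous class function. There are locally constant class functions $\phi_j:K\to E$ converging uniformly to $\phi$, and finitely supported families of scalars $(c_{j,\tau})_\tau$, such that
\[
\phi_j\sim\sum_\tau c_{j,\tau}\chi_{\sigma(\tau)}.
\]
Each map $\tau\mapsto c_{j,\tau}$ is $\Gal(\bQp/E)$-equivariant.
\end{lemma}

\begin{proof}
The reduction of $\phi$ modulo a power of $\varpi$ is a locally constant class function. So we may assume that $\phi$ is locally constant. We first make it orthogonal to all twists of the Steinberg representation $\St$ by an arbitrarily small change.

The number $c_\theta=\langle\phi,\St\otimes\theta\circ\det\rangle$ depends only on $\theta|_{\O_F^\times}$. It vanishes for all but finitely many such restrictions, as one sees from the central character. So $u=\sum_\theta c_\theta\theta$ is a locally constant function on $\O_F^\times$. It is Galois invariant, hence $E$-valued.

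For each non-zero residue class $\bar\nu$ choose $t(\bar\nu)\in\O_F$ such that $X^2-t(\bar\nu)X+\bar\nu$ is irreducible over the residue field. Put
\[
\Omega_N=\{g\in K:\tr g\equiv t(\overline{\det g})\bmod\varpi_F^N\}.
\]
The elements of $\GL_2(\O_F/\varpi_F^N)$ with a given residually irreducible characteristic polynomial form one conjugacy class, of cardinality $(q-1)q^{2N-1}$. It follows that $\det$ pushes the Haar measure on $\Omega_N$ forward to $((q+1)q^{N-1})^{-1}$ times the Haar probability measure of $\O_F^\times$. The character of $\St$ is $-1$ on $\Omega_N$. So the function
\[
\psi_N=(q+1)q^{N-1}\,(u\circ\det)\,1_{\Omega_N}
\]
satisfies $\langle\psi_N,\St\otimes\theta\circ\det\rangle=-c_\theta$ for all $\theta$. Also $\psi_N\to0$ uniformly, because $q^N\to0$ in $E$. Set $\phi_j=\phi+\psi_j$.

For each $\tau$ choose an infinite-dimensional irreducible $\pi_\tau$ whose parameter has inertial type $\tau$ and $N=0$. Its restriction to $K$ depends only on $\tau$. The numbers $c_{j,\tau}=\langle\phi_j,\pi_\tau\rangle$ are Galois equivariant and vanish for almost all $\tau$. The function $\phi_j-\sum_\tau c_{j,\tau}\chi_{\sigma(\tau)}$ is orthogonal to all supercuspidal representations, all full principal series and all twists of $\St$. These span the Grothendieck group of finite length representations of $G$, which proves the lemma.
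\end{proof}

When $\phi=\chi_\sigma$ we call $(c_{j,\tau})$ an \emph{approximation} of $\sigma$. This notion involves no Galois representation.

\begin{lemma}\label{lem:orb}
Let $\phi:K\to E$ be a locally constant class function and let $\epsilon>0$. There is a locally constant class function $\phi'\sim\phi$ with $\sup_K|\phi'|\le\max(\|\phi\|_{\mathrm{orb}},\epsilon)$.
\end{lemma}

\begin{proof}
Let $g\in K$ have trace $t$ and determinant $\nu$. Let $i$ be maximal such that $g$ is scalar modulo $\varpi_F^i$, and let $m=\lfloor v_F(t^2-4\nu)/2\rfloor$. Then $0\le i\le m\le\infty$. If $i<\infty$, then $g$ is $K$-conjugate to
\[
\frac t2+\varpi_F^i\begin{pmatrix}0&(t^2-4\nu)/4\varpi_F^{2i}\\1&0\end{pmatrix}.
\]
Write $\phi(t,\nu,i)$ for the value of $\phi$ at this matrix.

Let $\gamma\in K$ be regular semisimple. The order $\O_F[\gamma]$ has conductor $m$. Up to $F[\gamma]^\times$, the $\gamma$-stable lattices are the orders of conductor $j\le m$. Therefore
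\begin{equation}\label{eq:orb}
O_\gamma(\phi)=\phi(t,\nu,m)+(q-\delta)\sum_{j=1}^mq^{j-1}\phi(t,\nu,m-j),
\end{equation}
where $\delta=1,-1,0$ according as $F[\gamma]$ is split, unramified or ramified. Take $\gamma$ unramified with $t=2z$ fixed, and let $m\to\infty$. Then $O_\gamma(\phi)\to\frac2{1-q}\phi(z)$ in $E$. So $|\phi(z)|\le\|\phi\|_{\mathrm{orb}}$ for every scalar $z\in\O_F^\times$.

Suppose that $\phi$ factors through $\GL_2(\O_F/\varpi_F^N)$, and let $M\ge N$. Define
\[
\phi'(g)=\begin{cases}
O_g(\phi)&\text{if }i=m\le M,\\
\sum_{l=0}^Mq^{M-l}\phi(t,\nu,l)&\text{if }i=M<m,\\
\phi(g)&\text{if }i>M,\\
0&\text{otherwise.}
\end{cases}
\]
The four regions are open and closed, and $\phi'$ is locally constant. By \eqref{eq:orb} it has the same orbital integrals as $\phi$. For $l\ge N$ we have $\phi(t,\nu,l)=\phi(t/2)$. Hence $\sup|\phi'|\le\max(\|\phi\|_{\mathrm{orb}},|q|^{M-N}\sup|\phi|)$, and it remains to take $M$ large.
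\end{proof}

\section{Patched modules}\label{sec:patched}
\subsection{The auxiliary type}
The construction of $\Minf$ requires a type at the other places above $p$. We choose it so that these places introduce no denominators.

\begin{lemma}\label{lem:aux}
There are an inertial type $\tau_0$, a finite homomorphism $S_0=\O\br{t_1,\dots,t_{d+4}}\to R_0:=R(\sigma(\tau_0))$, and an element $f_0\in R_0$ with $|\Tr_{R_0/S_0}(f_0)|=1$.
\end{lemma}

\begin{proof}
The irreducible components $\X_{\bsigma}$ of $\X_{\mathrm{red}}$ are indexed by Serre weights. By \cite{CEGS} (see also \cite[\S8.6]{EG}), the special fibre of $\X(\sigma(\tau))$ has cycle $\sum_{\bsigma}m_{\bsigma}(\tau)Z_{\bsigma}$, where $m_{\bsigma}(\tau)$ is the multiplicity of $\bsigma$ in the reduction of $\sigma(\tau)$. Here $Z_{\bsigma}=\X_{\bsigma}$, unless $\bsigma$ is the twist of the Steinberg weight by a character $\theta$, in which case $Z_{\bsigma}=\X_{\bsigma}+\X_\theta$.

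Choose $\bsigma$ with $\rbar\in\X_{\bsigma}$. We claim that $\X_{\bsigma}$ has multiplicity one for some $\tau_0$. If $\dim\bsigma=1$, take a scalar type lifting $\bsigma$. If $1<\dim\bsigma<q$, take a tame principal series type containing $\bsigma$; its reduction is multiplicity free.

Suppose that $\bsigma$ is the twist of the Steinberg weight by $\theta$. Let $J$ be the Iwahori subgroup and $\alpha$ its mod $p$ root character. Take a principal series type $\Ind_{K_0(\varpi_F^2)}^K\psi$ with $\bar\psi=\alpha\theta$. Its reduction has the same constituents as
\[
\Ind_J^K\bar\psi\ \oplus\bigoplus_{j\bmod q-1}\Ind_J^K\bar\psi\alpha^j.
\]
Since $\alpha\ne1$, exactly one of the inducing characters is $\theta$. So $\bsigma$ occurs once, and the claim follows.

By versality, $\Spec R_0/\varpi$ has a component of multiplicity one. By the Cohen--Gabber theorem \cite[\S7]{GO}, $(R_0/\varpi)_{\mathrm{red}}$ is finite and generically \'etale over a power series ring over $k$. Lift this to $S_0\to R_0$. The localization of $R_0$ at the prime $(\varpi)$ of $S_0$ is finite free over a discrete valuation ring. Its reduction has a separable field extension as a direct factor. So the trace is non-zero modulo $\varpi$.
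\end{proof}

\subsection{The module $\Minf$}
Two-dimensional potentially Barsotti--Tate representations are potentially diagonalizable \cite[Lemma 4.4.1]{GK}. We may therefore run the construction of \cite[\S2]{CEG+} with the type $\sigma(\tau_0)$ at the other places above $p$.

The result is a module $\Minf$ over $\Rinf=R\ctimes_\O R'$ with a commuting action of $G$. Here $R'$ is a power series ring over a completed tensor power of $R_0$. We write the action of $G$ on the right. For a $K$-stable lattice $\sigma^\circ\subset\sigma$ put $\Minf(\sigma^\circ)=\Minf\otimes_{\O\br K}\sigma^\circ$, and use the same notation for Serre weights. The following properties are proved in \cite[Proposition 2.10, Lemmas 4.17 and 4.18]{CEG+}.
\begin{enumerate}
\item[(M1)] There is a local map $S_\infty\to\Rinf$, with $S_\infty$ a power series ring over $\O$ of dimension $\dim R'+d+4$, such that $\Minf$ is finitely generated and projective over $S_\infty\br K$.
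\item[(M2)] For each type $\sigma$ there is an idempotent $e_\sigma\in(R(\sigma)\ctimes R')[1/p]$ such that $\Minf(\sigma^\circ)[1/p]$ is a locally free module of rank one over $e_\sigma(R(\sigma)\ctimes R')[1/p]$.
\item[(M3)] $\H(\sigma)$ acts on $\Minf(\sigma^\circ)[1/p]$ through $\eta$.
\end{enumerate}
By \cite[Theorem A.4.1]{BLGG} there are automorphic lifts on any prescribed potentially diagonalizable components at the places above $p$. As in the proof of \cite[Corollary 5.4]{CEG+}, this gives:
\begin{enumerate}
\item[(M4)] $e_\sigma=1$ at every point whose image in $\Spec R(\sigma)[1/p]$ is potentially diagonalizable. In particular $e_{\sigma(\tau)}=1$ for all $\tau$.
\end{enumerate}
Taking tensor products in Lemma \ref{lem:aux}, we obtain a power series ring $S'$ over $\O$, a finite generically \'etale map $S'\to R'$, and $f_0'\in R'$ with $|\Tr_{R'/S'}(f_0')|=1$.

\subsection{The character of $\Minf$}
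Fix a parameter ring $S\to R\br x$. Put $\tM=\Minf\ctimes\O\br x$ and $\tS=S\ctimes S'$, so that $\tS$ acts on $\tM$ through $\Rinf\br x$. Put $\Lambda=\tS\br K$ and $Q=\Frac\tS$.

\begin{lemma}\label{lem:proj}
The $\Lambda$-module $\tM$ is finitely generated and projective.
\end{lemma}

\begin{proof}
By (M1), $\tM$ is flat over $\O\br K$. A Serre weight $\bsigma$ is a constituent of the reduction of some $\sigma(\lambda)$. So $\tM(\bsigma)$ is a subquotient of $\tM(\sigma(\lambda)^\circ)$, and it is finite over $\tS$ by (M2). The topological Nakayama lemma now shows that $\tM$ is finitely generated over $\Lambda$.

Again by (M1), $\tM(\bsigma)$ is finite free over $S_\infty\br x/\varpi$. If it is non-zero, its depth over $\Rinf\br x$ is therefore $\dim\tS-1$, and so is its depth over $\tS$. Thus it is free over the regular ring $\tS/\varpi$.

Let $P\to\tM$ be a projective envelope over $\Lambda$, with kernel $N$. The sequence
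\[
0\to N(\bsigma)\to P(\bsigma)\to\tM(\bsigma)\to0
\]
is exact by flatness, and it splits over $\tS/\varpi$. By minimality of $P$, the map $P(\bsigma)\to\tM(\bsigma)$ is an isomorphism modulo the maximal ideal of $\tS$. So $N(\bsigma)\otimes_{\tS}k=0$ for all $\bsigma$, whence $N=0$.
\end{proof}

\begin{prop}\label{prop:char}
For each $f\in\Rinf\br x$ there is an $\tS$-valued measure $\tilde\mu_f$ on $G$ such that:
\begin{enumerate}
\item $\tr_{\tS}\big(fh\mid\tM(\sigma^\circ)[1/p]\big)=\int\tr h\,d\tilde\mu_f$ for every continuous finite-dimensional representation $\sigma$ of $K$ and every $h\in\H(\sigma)$;
\item $\int\phi\,d\tilde\mu_f=0$ for every locally constant class function $\phi\sim0$ on $K$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:proj} there are $m_1,\dots,m_s\in\tM$ and $\Lambda$-linear maps $\xi_i:\tM\to\Lambda$ with $m=\sum_im_i\xi_i(m)$ for all $m$. Regard elements of $\Lambda$ as $\tS$-valued measures on $K$, and define
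\[
\int\phi\,d\tilde\mu_f=\sum_{g\in K\backslash G}\ \sum_{i=1}^s\int_K\phi(ug)\,d\xi_i(fm_ig^{-1})(u).
\]
The sum is finite for $\phi\in C_c(G,\O)$, and it does not depend on the coset representatives.

The map $m\otimes v\mapsto(\xi_i(m)v)_i$ embeds $\tM(\sigma^\circ)$ in $(\tS\otimes\sigma^\circ)^s$, with retraction $(v_i)\mapsto\sum m_i\otimes v_i$. The operator $fh$ is given by
\[
m\otimes v\longmapsto\sum_{g\in K\backslash G}fmg^{-1}\otimes h(g)v.
\]
Its trace is therefore $\sum_g\sum_i\tr\big(\xi_i(fm_ig^{-1})h(g)\mid\tS\otimes\sigma\big)$. Since $\sigma(u)h(g)=h(ug)$, this proves (1).

For (2), let $\mathcal V$ be the space of $G$-smooth vectors in $\Hom_{\tS}(\tM,Q)$. For smooth $\sigma$ we have $\Hom_K(\sigma,\mathcal V)=\Hom_{\tS}(\tM(\sigma^\circ),Q)$. So $\mathcal V$ is an admissible representation of $G$ over $Q$, and $f$ commutes with $G$. By (1), the identity
\[
\int\phi\,d\tilde\mu_f=\tr(f\phi^*\mid\mathcal V)
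\]
holds for smooth characters $\phi=\chi_\sigma$, hence for all locally constant class functions. The right side vanishes when $\phi^*$ is a sum of commutators.
\end{proof}

The $Q$-algebra $(R(\sigma)\br x\ctimes R')\otimes_{\tS}Q$ is the tensor product of the \'etale algebras $R(\sigma)\br x\otimes_SQ$ and $R'\otimes_{S'}Q$. Let $\widetilde\Tr_\sigma$ be its trace, so that $\widetilde\Tr_\sigma(f\otimes f')=\Tr_\sigma(f)\Tr_{R'/S'}(f')$. By (M2), (M3) and Proposition \ref{prop:char},
\begin{equation}\label{eq:char}
\widetilde\Tr_\sigma\big(e_\sigma\cdot(\eta(h)f\otimes f')\big)=\int\tr h\,d\tilde\mu_{f\otimes f'}
\end{equation}
for every type $\sigma$, and all $h\in\H(\sigma)$, $f\in R\br x$ and $f'\in R'$.

\begin{prop}\label{prop:limit}
The idempotent $e_\sigma$ lies in $R(\sigma)[1/p]$. For every approximation $(c_{j,\tau})$ of $\sigma$, every parameter ring and every $f\in R\br x$,
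\[
\Tr_\sigma(e_\sigma f)=\lim_{j\to\infty}\sum_\tau c_{j,\tau}\Tr_{\sigma(\tau)}(f)
\]
for the norm $|\cdot|$.
\end{prop}

\begin{proof}
Let $T_j(f)$ be the sum on the right, and let $\phi_j$ be as in Lemma \ref{lem:approx}. By Proposition \ref{prop:char}(2), \eqref{eq:char} and (M4),
\[
\int\phi_j\,d\tilde\mu_{f\otimes f'}=T_j(f)\Tr_{R'/S'}(f').
\]
The measure is bounded and $\phi_j\to\chi_\sigma$ uniformly. So the left side tends to $\widetilde\Tr_\sigma(e_\sigma\cdot(f\otimes f'))$.

Taking $f'=1$, we see that $T(f)=\lim T_j(f)$ exists, and that $T$ is an $S$-linear map which factors through $R(\sigma)\br x$. Hence $T(f)=\Tr_\sigma(ef)$ for a unique $e\in R(\sigma)\br x\otimes_S\Frac S$. Now $e_\sigma$ and $e\otimes1$ have the same trace pairing with every $f\otimes f'$. These elements span the \'etale algebra above, so $e_\sigma=e\otimes1$. This proves the formula.

Finally take $n=0$. Then $e$ is an idempotent in the total ring of fractions of the normal ring $R(\sigma)[1/p]$, so it lies in that ring.
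\end{proof}

\section{Varying the residual representation}\label{sec:vary}
Fix a type $\sigma$. By (X1), $\X$ is covered by finitely many smooth morphisms $\Spf A\to\X$, each with $A$ a Noetherian adic ring and of some constant relative dimension $n$. We call these \emph{charts}. The pullback of $\X(\sigma)$ to a chart is $\Spf A(\sigma)$, where $A(\sigma)$ is a $p$-adic quotient of $A$, flat and topologically of finite type over $\O$.

Let $P$ be a closed point of $\Spf A$, and extend scalars so that it is rational. A basis of the Galois representation over the completion $\hat A_P$ gives a residual representation $\rbar$, with framed deformation ring $R$. Changes of basis which are trivial modulo the maximal ideal contribute four variables $z=(z_1,\dots,z_4)$. By (X2), (X3) and smoothness we obtain an isomorphism of $R$-algebras
\begin{equation}\label{eq:versal}
\hat A_P\br z\cong R\br{x_1,\dots,x_n}.
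\end{equation}
It identifies the quotients attached to each type.

\begin{prop}\label{prop:alg}
There is an idempotent $e\in A(\sigma)[1/p]$ with the following property. For every closed point $P$, every basis as above and every choice of patched module for $\rbar$, the isomorphism \eqref{eq:versal} carries $e$ to $e_\sigma$.
\end{prop}

\begin{proof}
The reduced scheme of $\Spf A$ is affine of finite type and has dimension $d+n$. Lift a Noether normalization of it to a map $B=\O\langle t_1,\dots,t_{d+n}\rangle\to A$. Then $A(\sigma')$ is finite over $B$ for every type $\sigma'$.

Let $b$ be a maximal ideal of $B$. Extend scalars so that the finitely many points $P$ over $b$ are rational and have patched modules. For each of them, $\hat B_b\br z\to\hat A_P\br z$ is a parameter ring, and
\begin{equation}\label{eq:product}
A(\sigma')\otimes_B\hat B_b\br z=\prod_{P\mid b}\widehat{A(\sigma')}_P\br z.
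\end{equation}
Since this holds for every $b$, the $B$-algebra $A(\sigma')$ is torsion free and generically \'etale.

Choose an approximation of $\sigma$, and for $a\in A$ put
\[
T_j(a)=\sum_\tau c_{j,\tau}\Tr_{A(\sigma(\tau))/B}(a).
\]
This lies in $B[1/p]$ by the Galois equivariance in Lemma \ref{lem:approx}. By \eqref{eq:product} and Proposition \ref{prop:limit}, its image in $\hat B_b\br z[1/p]$ converges to $\sum_{P\mid b}\Tr_\sigma(e_{\sigma,P}\,a)$, where $e_{\sigma,P}$ is the idempotent at $P$.

The ring $B/\varpi$ is a domain, so $B[1/p]\to\hat B_b\br z[1/p]$ is an isometry. Hence $T_j(a)$ converges in $B[1/p]$ to an element $T(a)$. For every $b$ and all choices, this element satisfies
\[
T(a)=\sum_{P\mid b}\Tr_\sigma(e_{\sigma,P}\,a).
\]
Thus $T$ is $B$-linear and factors through $A(\sigma)$. Write $T(a)=\Tr_{A(\sigma)/B}(ea)$ with $e\in A(\sigma)\otimes_B\Frac B$. The trace form is non-degenerate, so $e$ maps to $(e_{\sigma,P})_{P\mid b}$ for every $b$. In particular $e^2=e$.

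Finally, the finite $B$-module $(A(\sigma)+Be)/A(\sigma)$ is killed by a power of $p$ after base change to each $\hat B_b\br z$. By faithful flatness it is $p$-power torsion, so $e\in A(\sigma)[1/p]$.
\end{proof}

Every $r:G_F\to\GL_2(\bZp)$ of type $\sigma$ comes from a point of a chart. By the proposition, the value $e(r):=e_\sigma(r)\in\{0,1\}$ depends only on the isomorphism class of the lattice $r$. We next show that it is constant on curves. By a \emph{curve} we mean a smooth, geometrically connected, one-dimensional affinoid space over a finite extension of $E$.

\begin{lemma}\label{lem:curve}
Let $C$ be a curve, and let $Z_0\to C$ and $Z_1\to C$ be morphisms from quasi-compact rigid spaces. If their images partition $C(\bQp)$, then $Z_0$ or $Z_1$ is empty.
\end{lemma}

\begin{proof}
We may assume that each $Z_i$ is a finite disjoint union of integral affinoids. Since $\O(C)$ is a Dedekind domain, each of these either maps to a point or is flat over $C$. In the second case its image is a finite union of affinoid subdomains \cite[Corollary 5.11]{BL}. So the image of $Z_i$ is the union of a quasi-compact open $U_i$ and a finite set.

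The set $(U_0\cup U_1)(\bQp)$ is closed for the $p$-adic topology and has finite complement. As $C(\bQp)$ has no isolated points, $U_0\cup U_1=C$. This is an admissible cover by disjoint opens, so one $U_i$ equals $C$. The other image is then empty.
\end{proof}

\begin{lemma}\label{lem:lattice}
The value $e(r)$ depends only on $V=r[1/p]$. It does not change when $V$ is twisted by a character of finite order.
\end{lemma}

\begin{proof}
After enlarging $E$, two stable lattices are joined by a path of stable lattices in the tree of $\GL_2(E)$. So it suffices to compare representations of the form $\left(\begin{smallmatrix}a_{11}&a_{12}\\\varpi a_{21}&a_{22}\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}a_{11}&\varpi a_{12}\\a_{21}&a_{22}\end{smallmatrix}\right)$ with $\O$-valued $a_{ij}$. Both are specializations of the representation
\[
\begin{pmatrix}a_{11}&sa_{12}\\ta_{21}&a_{22}\end{pmatrix}\quad\text{over}\quad\mathfrak C=\Spf\O\langle s,t\rangle/(st-\varpi).
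\]
This defines a morphism $\mathfrak C\to\X$ \cite[\S6.7]{EG}. The generic fibre $C$ of $\mathfrak C$ is a closed annulus, and each of its points gives a lattice in $V$.

Let $Z$ be the disjoint union, over the charts, of the generic fibres of $\mathfrak C\times_\X\Spf A(\sigma)$. It is affinoid by (X1), and it surjects onto $C$. Let $Z_i$ be the locus $e=i$. The value of $e$ depends only on the lattice, so the images of $Z_0$ and $Z_1$ are disjoint. Lemma \ref{lem:curve} gives the first assertion.

Twisting by a finite order character identifies the deformation rings of $\rbar$ with those of its twist. It also carries an approximation of $\sigma$ to an approximation of the twisted type. The second assertion therefore follows from Proposition \ref{prop:limit}, which determines $e_\sigma$.
\end{proof}

We may now write $e(V)$. Fix a finite Galois extension $L/F$ over which the inertial type of $\sigma$ is trivial.

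\begin{lemma}\label{lem:period}
For each chart there are a reduced affinoid $Y$, a morphism $Y\to\Sp A(\sigma)[1/p]$ which is surjective on points, and a family $D_Y$ on $Y$ of filtered $\varphi$-modules for $L$, whose fibre at each point $y$ is $D_{\mathrm{cris}}(r_y|_{G_L})$.
\end{lemma}

\begin{proof}
After a twist we may assume that the weights are effective. By construction \cite[\S\S4.5, 4.8]{EG}, $\X(\sigma)$ is the scheme-theoretic image of a proper morphism $\mathcal C\to\X$. Here $\mathcal C$ is a $p$-adic formal algebraic stack of finite type, carrying a family $\mathfrak M$ of Breuil--Kisin modules for $L$. Each lattice $r$ of type $\sigma$ lifts to $\mathcal C$, and the fibre of $\mathfrak M$ at such a point is the Breuil--Kisin module of $r|_{G_L}$. Let $Y$ be the reduced generic fibre of a smooth affine cover of $\mathcal C\times_\X\Spf A$.

Kisin recovers $D_{\mathrm{cris}}$ from the Breuil--Kisin module \cite[\S1.2]{Ki06}. The $\varphi$-module is the fibre at $u=0$ with $p$ inverted. The filtration is given by the relative position of $\mathfrak M$ and $\varphi^*\mathfrak M$ along the Eisenstein polynomial, transported by the unique $\varphi$-equivariant section over the open unit disc. The same construction applies in families \cite[\S5]{PR}. It commutes with passage to fibres, because $Y$ is reduced and the relative position, being given by $\lambda$, is constant.
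\end{proof}

\begin{prop}\label{prop:const}
Let $D_C$ be a family of filtered $(\varphi,\Gal(L/F))$-modules on a curve $C$. Suppose that every fibre is weakly admissible and corresponds to a representation $V_c$ of type $\sigma$. Then $e(V_c)$ is independent of $c\in C(\bQp)$.
\end{prop}

\begin{proof}
We first show that $e(V)=e(V')$ whenever $V,V'$ have type $\sigma$ and $\Hom_{G_L}(V,V')\neq0$. If one restriction to $G_L$ is reducible, so is the other. Then both are potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT}, and $e(V)=e(V')=1$ by (M4). Otherwise $V'$ is the twist of $V$ by a character of $\Gal(L/F)$, and Lemma \ref{lem:lattice} applies.

Let $Y$ be the disjoint union, over the charts, of the spaces of Lemma \ref{lem:period}. On $Y\times C$ consider the vector bundle of homomorphisms from the module underlying $D_Y$ to the module underlying $D_C$. Commuting with $\varphi$ and respecting the filtrations are linear conditions. So they define a Zariski closed subspace $Z$ of the associated projective bundle, and $Z$ is quasi-compact.

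There is a point of $Z$ above $(y,c)$ exactly when $\Hom_{G_L}(r_y[1/p],V_c)\ne0$. Every $V_c$ is isomorphic to some $r_y[1/p]$, so $Z\to C$ is surjective. Let $Z_i$ be the open and closed subspace on which $e(r_y)=i$. By the first paragraph its image is $\{c:e(V_c)=i\}$. We conclude by Lemma \ref{lem:curve}.
\end{proof}

\section{Main results}\label{sec:main}
\begin{thm}\label{thm:auto}
For every $\rbar$ and every type $\sigma$ we have $e_\sigma=1$.
\end{thm}

\begin{proof}
Let $V$ have type $\sigma=\sigma(\lambda)\otimes\sigma(\tau)$. We take $L$ to contain all quadratic extensions of $F$. By Proposition \ref{prop:const} and (M4), it suffices to join $V$, by a chain of weakly admissible families on curves, to a representation which is reducible on $G_L$.

Extend each embedding $\kappa$ to $L$. A filtered $(\varphi,\Gal(L/F))$-module of the given type then amounts to a 2-dimensional representation $W$ of $W_F$ with inertial type $\tau$, together with a line $\ell_\kappa\subset W$ for each $\kappa$; see \cite[Proposition 4.1]{BS}. This is linear algebra, and it holds in families.

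Fix a Frobenius element $\Phi\in W_F$, arithmetic or geometric according to the normalization. For a stable line $W'\subset W$, the Newton number of $W'$ minus the smallest Hodge number a line can have is of the form
\[
w(W')=w_0\,\big(v_p(\Phi\mid W')-\beta\big),
\]
with rational constants $w_0>0$ and $\beta$. Weak admissibility means that $v_p(\det(\Phi\mid W))$ has a prescribed value, which is greater than $2\beta$, and that
\begin{equation}\label{eq:wa}
w(W')\ \ge\sum_{\kappa:\ \ell_\kappa=W'}(a_\kappa-b_\kappa)\qquad\text{for every stable line }W'.
\end{equation}
Equality for some $W'$ makes the Galois representation reducible.

\emph{Step 1: we may assume that $W$ has at most two stable lines.} Otherwise $W_F$ acts by scalars. Replace the action of $\Phi$ by $\Phi(1+tN)$, where $N\ne0$ is nilpotent and $|t|\le1$. This only removes conditions from \eqref{eq:wa}, and at $t=1$ there is one stable line.

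\emph{Step 2: we may replace all the $\ell_\kappa$ by any one non-stable line $\ell$.} Choose a morphism $\mathbb A^1\to\mathbb P(W)^d$ with value $(\ell_\kappa)$ at $0$ and $(\ell,\dots,\ell)$ at $1$. Outside a finite set of parameters no line is stable. There the right side of \eqref{eq:wa} is zero, so the module is weakly admissible. It is also weakly admissible at $0$ and $1$. Remove from the closed unit disc small open discs around the remaining parameters. What is left is a curve containing $0$ and $1$.

\emph{Step 3: $W$ is irreducible.} Since $p>2$, $W$ is induced from a quadratic extension. So there is an isomorphism $s:W\to W\otimes\epsilon$ with $\epsilon$ quadratic and non-trivial. Take for $\ell$ an eigenline of $s$. The map $s$ defines a non-scalar endomorphism of the $\varphi$-module, which commutes with $\Gal(L/F)$ up to sign. Hence it preserves the filtration at every embedding of $L$. The resulting representation is reducible on $G_L$.

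\emph{Step 4: $W$ is reducible and $\tau$ is not scalar.} Then $W=W_1\oplus W_2$. Keep $\ell$ fixed, and twist $W_1$ and $W_2$ by the unramified characters taking $\Phi$ to $t$ and $t^{-1}$. The conditions $w(W_i)\ge0$ define a closed annulus containing $t=1$. On its boundary one of them is an equality.

\emph{Step 5: $\tau$ is scalar.} Let $v$ span $\ell$. In the basis $v,\Phi v$, the operator $\Phi$ is a companion matrix. Keep its determinant fixed and vary its trace $t$. The line $\ell$ is never stable. So \eqref{eq:wa} says that both eigenvalues have valuation at least $\beta$, which means $v_p(t)\ge\beta$. This is a closed disc. Where $v_p(t)=\beta$, one eigenvalue has valuation $\beta$, and equality holds in \eqref{eq:wa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:BM}]
Some coefficient of the power series $\Tr_{R'/S'}(f_0')$ is a unit. So there is a continuous $\O$-linear map $\rho:S'\to\O$ which takes this series to $1$. Put
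\[
\mu_f=(\mathrm{id}_S\ctimes\rho)\circ\tilde\mu_{f\otimes f_0'}.
\]
By Theorem \ref{thm:auto}, formula \eqref{eq:char} reads
\[
\Tr_\sigma(\eta(h)f)\,\Tr_{R'/S'}(f_0')=\int\tr h\,d\tilde\mu_{f\otimes f_0'}.
\]
Applying $\mathrm{id}_S\ctimes\rho$ gives (1).

Both sides of (2) are continuous for the supremum norm, so we may assume that $\phi$ is locally constant. Let $\phi'$ be as in Lemma \ref{lem:orb}. By Proposition \ref{prop:char}(2),
\[
\Big|\int\phi\,d\mu_f\Big|=\Big|\int\phi'\,d\mu_f\Big|\le\max(\|\phi\|_{\mathrm{orb}},\epsilon).
\]
Let $\epsilon$ tend to $0$. The corollary follows from (1) with $h=1$, together with (2).
\end{proof}

\begin{corollary}\label{cor:weights}
Fix a parameter ring, an element $f\in R\br x$ and an inertial type $\tau$. Write $T(\lambda)=\Tr_{\sigma(\lambda)\otimes\sigma(\tau)}(f)$.
\begin{enumerate}
\item If $\lambda\equiv\lambda'$ modulo the exponent of $\GL_2(\O_F/p^m)$, then $T(\lambda)\equiv T(\lambda')\pmod{p^m}$. For $F=\Qp$ this exponent divides $(p^2-1)p^m$.
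\item $T$ extends to a continuous function on $(\hat\Z^2)^d$. The extension changes sign when any one pair $a_\kappa,b_\kappa$ is interchanged.
\item For each type $\sigma$ there are finitely supported families $(c_{j,\tau'})_{\tau'}$, independent of $\rbar$, $S$ and $f$, such that
\[
\Tr_\sigma(f)=\lim_{j\to\infty}\sum_{\tau'}c_{j,\tau'}\Tr_{\sigma(\tau')}(f).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Let $g\in K$ have eigenvalues $\alpha_1,\alpha_2$. The character of $\Sym^{a-b-1}\otimes\det^b$ at $g$ is
\[
\frac{\alpha_1^a\alpha_2^b-\alpha_1^b\alpha_2^a}{\alpha_1-\alpha_2}.
\]
For all $a,b\in\Z$ this equals $(\det g)^b$ times the lower left entry of $\left(\begin{smallmatrix}\tr g&-\det g\\1&0\end{smallmatrix}\right)^{a-b}$. So its class modulo $p^m$ depends only on $(a,b)$ modulo the exponent of $\GL_2(\O_F/p^m)$. It is also antisymmetric in $a$ and $b$. Since the regular weights are dense in $(\hat\Z^2)^d$, (1) and (2) follow from Corollary \ref{cor:BM}. Part (3) is Proposition \ref{prop:limit} combined with Theorem \ref{thm:auto}.
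\end{proof}

\begin{corollary}\label{cor:families}
Let $\mathbb T=R\br{x_1,\dots,x_n}/(t_1,\dots,t_{d+4+n})$, where the $t_i$ lie in the maximal ideal. Suppose that $\mathbb T(\sigma)=\mathbb T\otimes_RR(\sigma)$ is finite over $\O$ for every type $\sigma$. Then for each $f\in\mathbb T$ there is an $\O$-valued measure $\mu_f$ on $G$ such that
\[
\sum_{y:\mathbb T(\sigma)\to\bQp}m_y\,\eta(h)(y)\,f(y)=\int_G\tr h\,d\mu_f
\]
for all $\sigma$ and all $h\in\H(\sigma)$. Here $m_y$ is the length of $\mathbb T(\sigma)\otimes_\O\bQp$ at $y$.
\end{corollary}

\begin{proof}
By Nakayama's lemma the $t_i$ define a parameter ring $S$. Lift $f$ to $R\br x$ and apply Theorem \ref{thm:main}. The algebra $R(\sigma)\br x[1/p]$ is projective over $S[1/p]$, so its trace commutes with the specialization $t_i\mapsto0$.
\end{proof}

\begin{rmk}
Theorem \ref{thm:auto} also gives the usual Breuil--M\'ezard identities for the rings $R(\sigma)$, by the standard formalism \cite{Ki09,GK,EG14}. Indeed, the cycle of $\Minf(\sigma^\circ)/\varpi$ is additive in the reduction of $\sigma$, and it is the product of the cycles of $R(\sigma)/\varpi$ and $R'/\varpi$.
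\end{rmk}

\begin{rmk}
I do not know whether Corollary \ref{cor:BM} has a converse, that is, whether the supremum of its left side over all $\rbar$, $S$ and $f$ equals $\|\sum_i c_i\chi_{\sigma_i}\|_{\mathrm{orb}}$.
\end{rmk}

\end{document}
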